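\documentclass[11pt]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\pr}{pr}

\title{On K\"ahler extensions by free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group contains a free group of rank $74$ as a normal subgroup. Every sufficiently large finite rank occurs as well. This answers a question of Nicol\'as. It also shows that Gromov's theorem on the first $\ell^2$-Betti number does not extend to finitely generated normal subgroups of K\"ahler groups, answering a question of Hughes, Llosa Isenrich, Py, Stover and Vidussi. In the opposite direction, we settle the other half of Nicol\'as's question by excluding free products of indecomposable groups other than $\Z$. The main ingredient of the construction is a Kodaira fibration carrying an unexpected holomorphic $1$-form.
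\end{abstract}

\maketitle

\section{Introduction}

A group is called \emph{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold; see \cite{ABCKT96} for background. This paper is about the finitely generated normal subgroups of such groups. Write $S_g$ for the fundamental group of a closed orientable surface of genus $g\geq 2$, and $F_n$ for the free group of rank $n$. The group $S_g$ is normal in many K\"ahler groups. Besides products, there are the fundamental groups of \emph{Kodaira fibrations}, that is, of compact complex surfaces with a holomorphic submersion onto a curve whose fibers are connected and not all isomorphic. Bregman and Zhang \cite{BZ16} proved that when the quotient is abelian, every K\"ahler extension by $S_g$ is virtually a product.

We consider what happens when the closed surface is replaced by a punctured one. The following is the first half of a question of Nicol\'as \cite[Question 1]{Nic21}.

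\begin{question}\label{FreeQuestion}
Let $n\geq 2$. Is there a K\"ahler group $E$ which fits into an exact sequence
\begin{equation}\label{Extension}
1\rightarrow F_n\rightarrow E\rightarrow Q\rightarrow 1\,?
\end{equation}
\end{question}

The known restrictions suggest a negative answer. By Arapura--Bressler--Ramachandran \cite{ABR92}, no K\"ahler group maps onto $F_n$ with finitely generated kernel. Hence $F_n\times Q$ is never K\"ahler, and the monodromy $Q\rightarrow\Out(F_n)$ of (\ref{Extension}) must have infinite image. Moreover, Gromov \cite{Gro89} proved that a K\"ahler group with positive first $\ell^2$-Betti number is a surface group up to finite index and finite kernel. Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite[Question 8.1]{HLPSV25} asked whether the same holds for every finitely generated normal subgroup of a K\"ahler group, and pointed out that the case of free groups was open. We prove

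\begin{thm}\label{Main}
Let $n=74$ or $n\geq 5186$. There exist a smooth connected complex projective surface $Y$, a Kodaira fibration $X$ over a curve of genus $2$, and an exact sequence
\[1\rightarrow F_n\rightarrow \pi_1(Y)\rightarrow \pi_1(X)\rightarrow 1.\]
More generally, this holds whenever $n=72d+k+1$ with $1\leq k\leq d$.
\end{thm}

Thus the answer to Question \ref{FreeQuestion} is yes. Since $b_1^{(2)}(F_n)=n-1$, the answer to \cite[Question 8.1]{HLPSV25} is no.

\begin{rmk}
The groups $\pi_1(Y)$ are built from one free group and two surface groups by extensions, so they are torsion-free and have finite classifying spaces. They are also residually finite. Indeed, an extension of $Q$ by a centerless group $N$ embeds in $\Aut(N)\times Q$, and $\Aut(N)$ is residually finite when $N$ is finitely generated and residually finite.
\end{rmk}

Earlier work on this problem produced obstructions. Nicol\'as \cite{Nic21} extended the theorem of Bregman--Zhang to all extensions by $S_g$ whose monodromy preserves a non-trivial conjugacy class, and excluded several amalgams and HNN extensions as normal subgroups. Our construction follows the strategy of Toledo's examples of non-residually finite K\"ahler groups \cite{Tol93}: we contract a divisor to a point and apply the Lefschetz theorem of Goresky--MacPherson to its complement. For us the divisor is the diagonal in the fiber square of a Kodaira fibration. The difficulty is to contract it by a morphism to projective space. We do so with the Albanese map of the following surface.

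\begin{thm}\label{Kodaira}
Let $C$ be a smooth projective curve of genus $2$. There exist a smooth connected projective surface $X$ and a finite map $(x,y):X\rightarrow C\times C$ of degree $27$, branched exactly along the diagonal, such that $x$ and $y$ are Kodaira fibrations with fibers of genus $37$, and $X$ carries a holomorphic $1$-form which is not pulled back from $C\times C$.
\end{thm}

The construction of such fibrations as branched covers of products goes back to Kodaira \cite{Kod67} and Atiyah \cite{Ati69}, and our surface is modelled on the Heisenberg covers of $C\times C$ studied by Causin--Polizzi \cite{CP19}. The new feature is the additional $1$-form. In the terminology of Bregman \cite{Bre18}, the cover is not maximal.

The second half of Nicol\'as's question asks about free products of three or more freely indecomposable groups; the case of two factors is \cite[Theorem B]{Nic21}. Here the answer is negative. We also show that some restriction on $n$ in Theorem \ref{Main} is necessary, although we do not determine the exact set of ranks which occur.

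\begin{thm}\label{Products}
Let $N$ be either $F_2$ or a free product $A_1*\cdots *A_m$, where $m\geq 2$ and each $A_i$ is non-trivial, freely indecomposable and not infinite cyclic. Then $N$ is not isomorphic to a normal subgroup of a K\"ahler group.
\end{thm}

\section{Constructions of K\"ahler groups}

We will first realize the group in Theorem \ref{Main} as the fundamental group of a non-compact threefold, and then cut this threefold down to a compact surface. This section explains the second step. All varieties are defined over $\C$. We use the following special case of the Lefschetz theorem for non-proper maps.

\begin{thm}\label{Lefschetz}$($Goresky--MacPherson \cite[Part II, \S1.1]{GM88}$)$
Let $U$ be a smooth connected quasi-projective threefold and $\Phi:U\rightarrow\PP^r$ a morphism with finite fibers. For a general hyperplane $H$, the preimage $\Phi^{-1}(H)$ is connected and $\pi_1(\Phi^{-1}(H))\rightarrow\pi_1(U)$ is an isomorphism.
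\end{thm}

Our maps will have some one-dimensional fibers, so we need a variant. It can also be read off from the general statement in \cite{GM88}, but the deduction from Theorem \ref{Lefschetz} is short.

\begin{proposition}\label{Contract}
Let $T$ be a smooth connected projective threefold and $\Phi:T\rightarrow\PP^r$ a morphism with three-dimensional image. Let $\Delta$ be the union of all irreducible surfaces in $T$ on which $\Phi$ is constant. For a general hyperplane $H$, the preimage $Y=\Phi^{-1}(H)$ is a smooth connected projective surface disjoint from $\Delta$, and $\pi_1(Y)\cong\pi_1(T\setminus\Delta)$.
\end{proposition}

\begin{proof}
Let $U\subset T$ be the set of points which are isolated in their fiber. It is Zariski open and non-empty. Put $R=T\setminus U$. Then $\Delta$ is a union of irreducible components of $R$; let $R_1,\ldots,R_l$ be the other components of dimension $2$. A general $H$ misses the finite set $\Phi(\Delta)$, so $Y\cap\Delta=\emptyset$. By Bertini's theorem, $Y$ is smooth, is transverse to the smooth locus of $R$, and contains no component of $R$ or of its singular locus. In particular $Y\cap U$ is dense in $Y$. By Theorem \ref{Lefschetz}, $Y$ is connected and
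\begin{equation}\label{OpenIso}
\pi_1(Y\cap U)\xrightarrow{\ \cong\ }\pi_1(U).
\end{equation}

Recall that the fundamental group of the complement of a proper analytic subset in a connected complex manifold maps onto that of the manifold, and that the kernel is normally generated by one meridian for each component of codimension one. Thus $\pi_1(T\setminus\Delta)$ is obtained from $\pi_1(U)$ by killing meridians of the $R_i$. Likewise $\pi_1(Y)$ is obtained from $\pi_1(Y\cap U)$ by killing meridians of the components of the curves $Y\cap R_i$. By transversality, a meridian in $Y$ of a component of $Y\cap R_i$ is a meridian of $R_i$. Finally, each $Y\cap R_i$ is non-empty, because $\Phi(R_i)$ is projective of positive dimension. Therefore (\ref{OpenIso}) identifies the two kernels.
\end{proof}

Here is the example we have in mind. Let $y:X\rightarrow C$ be a Kodaira fibration with fibers of genus $g$, let
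\[T=X\times_CX=\{(s,s')\in X\times X: y(s)=y(s')\},\]
and let $\Delta_X\subset T$ be the diagonal. The projection $\pr_2:T\rightarrow X$ is a proper submersion with connected fibers, and $\Delta_X$ is a section of it. So $T$ is a smooth connected projective threefold, and $T\setminus\Delta_X$ is a fiber bundle over $X$ whose fiber is a once-punctured surface of genus $g$. As $X$ is aspherical, we get an exact sequence
\begin{equation}\label{Bundle}
1\rightarrow F_{2g}\rightarrow\pi_1(T\setminus\Delta_X)\rightarrow\pi_1(X)\rightarrow 1.
\end{equation}
To apply Proposition \ref{Contract} we need a generically finite morphism which is constant on $\Delta_X$ and on no other surface. Negativity of the normal bundle does not by itself provide a morphism to projective space; compare Keel's examples of nef and big line bundles which are not semi-ample \cite{Kee99}. We will use a special property of one particular fibration.

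\section{Theta divisors and covers}\label{Covers}

We start with some standard facts about abelian varieties, for which see \cite{BL04}. A line bundle $\Theta$ is \emph{symmetric} if $[-1]^*\Theta\cong\Theta$. Every polarization is represented by a symmetric line bundle, and a symmetric line bundle in $\Pic^0$ is $2$-torsion. If $\Theta$ is symmetric, the theorem of the cube gives $[m]^*\Theta\cong\Theta^{m^2}$ and
\begin{equation}\label{Cube}
(g_1+g_2)^*\Theta\otimes(g_1-g_2)^*\Theta\cong g_1^*\Theta^2\otimes g_2^*\Theta^2
\end{equation}
for any two morphisms $g_1,g_2$ from a variety to the abelian variety.

Fix a curve $C$ of genus $2$, with hyperelliptic involution $\iota$ and a Weierstrass point $w$. Embed $C$ in its Jacobian $J=V/\Lambda$ by $p\mapsto p-w$. Then $\Theta=\OO_J(C)$ is a symmetric line bundle defining a principal polarization. By adjunction, $\Theta|_C\cong K_C\cong\OO_C(2w)$. Let $x,y:C\times C\rightarrow C\subset J$ be the projections, $\delta=x-y:C\times C\rightarrow J$ the difference map, and $\Delta_C$ the diagonal.

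\begin{lemma}\label{Difference}
With this notation:
\begin{enumerate}
\item $\delta$ is surjective, $\delta^{-1}(0)=\Delta_C$, and all other fibers of $\delta$ are finite.
\item $(2x-y)^*\Theta\otimes x^*\Theta^{-3}\cong\OO_{C\times C}(2\Delta_C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two distinct effective divisors of degree $2$ on $C$ are linearly equivalent only if both are canonical. So if $p\neq q$ and $p-q\sim p'-q'$, then $(p',q')$ is $(p,q)$ or $(\iota q,\iota p)$. This proves (1).

For the same reason, $p+w\sim q+r$ holds for some $r\in C$ exactly when $p=q$, $p=w$ or $q=w$. The divisor $\delta^*C$ has degree $C\cdot C=2$ on the fibers of $x$ and of $y$, so each of these three components has multiplicity one:
\[\delta^*C=\Delta_C+\{w\}\times C+C\times\{w\}.\]
Hence $\delta^*\Theta^2\cong\OO(2\Delta_C)\otimes x^*\Theta\otimes y^*\Theta$. On the other hand, (\ref{Cube}) with $g_1=x$ and $g_2=\delta$ reads $(2x-y)^*\Theta\otimes y^*\Theta\cong x^*\Theta^2\otimes\delta^*\Theta^2$. Together these give (2).
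\end{proof}

We next pass to an unramified cover on which the line bundle in (2) has a cube root. Choose a symplectic basis $a_1,a_2,b_1,b_2$ of $\Lambda$ for the Riemann form of $\Theta$, and set
\[\Lambda'=\langle a_1,a_2,3b_1,3b_2\rangle,\qquad J'=V/\Lambda'.\]
One third of the Riemann form is integral and unimodular on $\Lambda'$, so it is a principal polarization of $J'$. The identity of $V$ induces an isogeny $\psi:J'\rightarrow J$ of degree $9$, and multiplication by $3$ on $V$ induces an isogeny $\rho:J\rightarrow J'$. Both $\psi\rho$ and $\rho\psi$ are multiplication by $3$.

\begin{lemma}\label{Root}
The principal polarization of $J'$ is represented by a symmetric line bundle $\Theta'$ with $\psi^*\Theta\cong\Theta'^{\,3}$ and $\rho^*\Theta'\cong\Theta^3$.
\end{lemma}

\begin{proof}
Let $\Theta'_0$ be any symmetric representative. Then $\eta=\psi^*\Theta\otimes(\Theta_0')^{-3}$ is symmetric and lies in $\Pic^0(J')$, so $\eta^2$ is trivial. Thus $\Theta'=\Theta'_0\otimes\eta$ is symmetric and satisfies the first relation. The bundle $\rho^*\Theta'\otimes\Theta^{-3}$ is $2$-torsion for the same reason. Its cube is $[3]^*\Theta\otimes\Theta^{-9}\cong\OO_J$, so it is trivial.
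\end{proof}

Consider the abelian fourfold $B=J\times J'$ with its projections $x:B\rightarrow J$ and $u:B\rightarrow J'$. Define homomorphisms
\[y=2x-\psi u:B\rightarrow J,\qquad v=\rho x-2u:B\rightarrow J'.\]
Since $2y-\psi v=x$ and $\rho y-2v=u$, the map $(y,v):B\rightarrow B$ is an involution. The key observation is that this involution preserves the line bundle
\[L=u^*\Theta'\otimes x^*\Theta^{-1}.\]

\begin{lemma}\label{Symmetry}
$L\cong v^*\Theta'\otimes y^*\Theta^{-1}$.
\end{lemma}

\begin{proof}
Let $|\cdot|^2$ be the Hermitian form of $\Theta$ on $V$, so that the form of $\Theta'$ is $\frac13|\cdot|^2$. On $V\times V$ we have
\[\tfrac13|3x-2u|^2-|2x-u|^2=\tfrac13|u|^2-|x|^2.\]
Therefore the two line bundles differ by an element of $\Pic^0(B)=\Pic^0(J)\times\Pic^0(J')$, and it suffices to compare their restrictions to the two factors. By Lemma \ref{Root}, the restriction of $v^*\Theta'\otimes y^*\Theta^{-1}$ to $J\times\{0\}$ is $\Theta^3\otimes\Theta^{-4}=\Theta^{-1}$, and its restriction to $\{0\}\times J'$ is $\Theta'^{\,4}\otimes\Theta'^{\,-3}=\Theta'$. These are also the restrictions of $L$.
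\end{proof}

The map $(x,y):B\rightarrow J\times J$ is an isogeny with kernel $K=\{0\}\times\ker\psi$ of order $9$. Let $Z\subset B$ be the preimage of $C\times C$, and let $D\subset Z$ be the preimage of $\Delta_C$. Then $(x,y):Z\rightarrow C\times C$ is an unramified cover whose deck transformations are the translations $\tau_t$, $t\in K$. From now on, $x$ and $y$ will also denote the induced maps from any cover of $C\times C$ to $C$.

\begin{lemma}\label{Unramified}
The surface $Z$ has the following properties.
\begin{enumerate}
\item The fibers of $x,y:Z\rightarrow C$ are connected of genus $10$, and each meets $D$ transversally in $9$ points. In particular $Z$ is connected.
\item The map $\pi_1(Z)\rightarrow\pi_1(B)$ is surjective.
\item $L^3|_Z\cong\OO_Z(2D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\psi u=2x-y$, the cover $Z\rightarrow C\times C$ is the pullback of $\psi$ along $2x-y$. Its monodromy on the two factors is the surjection $\pi_1(C)\rightarrow\Lambda\rightarrow\Lambda/\Lambda'\cong(\Z/3)^2$ multiplied by $2$ and by $-1$, respectively. Both are onto, and (1) follows. The group $\pi_1(Z)$ is the preimage of $\pi_1(B)$ under the surjection $\pi_1(C\times C)\rightarrow\pi_1(J\times J)$, which gives (2). By Lemma \ref{Root} we have $L^3\cong(2x-y)^*\Theta\otimes x^*\Theta^{-3}$, so (3) follows from Lemma \ref{Difference}.
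\end{proof}

The next proposition is the source of the additional $1$-form.

\begin{proposition}\label{Nonvanishing}
$H^1(Z,L^{-1}|_Z)\neq0$.
\end{proposition}

\begin{proof}
The surface $Z$ is the transverse intersection of the divisors $x^{-1}(C)$ and $y^{-1}(C)$ in $B$. Tensor the Koszul resolution of its ideal sheaf $\mathcal I_Z$ with $L^{-1}$. By the definition of $L$ we have $L^{-1}\otimes x^*\Theta^{-1}\cong u^*\Theta'^{\,-1}$, and by Lemma \ref{Symmetry} we have $L^{-1}\otimes y^*\Theta^{-1}\cong v^*\Theta'^{\,-1}$. So we obtain
\[0\rightarrow u^*\Theta'^{\,-1}\otimes y^*\Theta^{-1}\rightarrow u^*\Theta'^{\,-1}\oplus v^*\Theta'^{\,-1}\rightarrow\mathcal I_Z\otimes L^{-1}\rightarrow0.\]
The map $(y,u):B\rightarrow J\times J'$ is an isogeny, so the first term is the inverse of an ample line bundle on a fourfold, and its $H^2$ and $H^3$ vanish. The only cohomology of $\Theta'^{\,-1}$ on $J'$ is a one-dimensional $H^2$. By the K\"unneth formula,
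\[H^2(B,u^*\Theta'^{\,-1})\cong H^0(J,\OO_J)\otimes H^2(J',\Theta'^{\,-1})\cong\C.\]
The same holds for $v^*\Theta'^{\,-1}$, which is the pullback of $u^*\Theta'^{\,-1}$ by the involution $(y,v)$. Hence $H^2(B,\mathcal I_Z\otimes L^{-1})\cong\C^2$. Using the K\"unneth formula once more,
\[H^2(B,L^{-1})\cong H^0(J,\Theta)\otimes H^2(J',\Theta'^{\,-1})\cong\C.\]
So the second map in the exact sequence
\[H^1(Z,L^{-1}|_Z)\rightarrow H^2(B,\mathcal I_Z\otimes L^{-1})\rightarrow H^2(B,L^{-1})\]
is not injective, and the proposition follows.
\end{proof}

We can now define $X$. Put $M=L^{-1}|_Z\otimes\OO_Z(D)$. By Lemma \ref{Unramified}(3),
\[M^3\cong\OO_Z(D),\qquad M^2\cong L|_Z.\]
Let $f:X\rightarrow Z$ be the cyclic triple cover branched along $D$ determined by $M$, and let $\zeta$ generate its deck group. As $D$ is smooth and non-empty, $X$ is a smooth connected projective surface. The eigensheaf decomposition for $\zeta$ is
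\begin{equation}\label{Eigen}
f_*\OO_X=\OO_Z\oplus M^{-1}\oplus M^{-2}.
\end{equation}
Theorem \ref{Kodaira} is contained in the first two parts of the next proposition, since forms pulled back from $C\times C$ are $\zeta$-invariant.

\begin{proposition}\label{Surface}
The surface $X$ has the following properties.
\begin{enumerate}
\item The maps $x,y:X\rightarrow C$ are Kodaira fibrations with fibers of genus $37$.
\item There is a holomorphic $1$-form $\alpha\neq0$ on $X$ with $\zeta^*\alpha=\lambda\alpha$, where $\lambda$ is a primitive cube root of unity. The pullback of $\alpha$ to every fiber of $x$ is non-zero.
\item If $g$ is an automorphism of $X$ with $f\circ g=\tau_t\circ f$ for some $t\in K$, then $t=0$ and $g$ is a power of $\zeta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Away from $f^{-1}(D)$, the map $(x,y)$ is a local isomorphism. Near a point of $f^{-1}(D)$, the surface is given in local coordinates by $z^3=x-y$, and both $(z,x)$ and $(z,y)$ are charts. So $x$ and $y$ are submersions. Each fiber is a triple cover of a curve of genus $10$, totally ramified at $9$ points. It is therefore connected, with Euler characteristic $3\cdot(-18)-18=-72$, so its genus is $37$. The fiber $y^{-1}(c)$ is mapped onto $C$ by $x$ with $c$ as the only branch point. By de Franchis's theorem a given curve has only finitely many non-constant maps to $C$, so the fibers of $y$ are not all isomorphic. The same argument applies to $x$.

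(2) By (\ref{Eigen}) and Proposition \ref{Nonvanishing}, $H^1(Z,M^{-2})$ is a non-zero summand of $H^1(X,\OO_X)$ on which $\zeta$ acts by a primitive cube root of unity. Hodge symmetry provides $\alpha$. Suppose its pullback to some fiber of $x$ is zero. Then the class $[\alpha]\in H^1(X;\C)$ vanishes on the kernel of $x_*:\pi_1(X)\rightarrow\pi_1(C)$, so it comes from $C$ and is $\zeta$-invariant. This forces $[\alpha]=0$, which is impossible for a non-zero holomorphic $1$-form.

(3) The existence of $g$ implies $\tau_t^*f_*\OO_X\cong f_*\OO_X$. By (\ref{Eigen}) and the Krull--Schmidt theorem \cite{Ati56}, $\tau_t^*M\cong M^j$ for some $j\in\{0,1,2\}$. The translation $\tau_t$ preserves each fiber of $x:Z\rightarrow C$, and $M$ has degree $3$ on these fibers, so $j=1$. Consequently the bundle $\tau_t^*L\otimes L^{-1}\in\Pic^0(B)$ is trivial on $Z$. This bundle is defined by a unitary character of $\pi_1(B)$, and a unitary flat line bundle on a compact connected complex manifold is holomorphically trivial only if its character is trivial. By Lemma \ref{Unramified}(2), we conclude that $\tau_t^*L\cong L$ on $B$. Restricting to $\{0\}\times J'$, we see that translation by $t$ preserves $\Theta'$. Since $\Theta'$ is principal, $t=0$. Thus $g$ is a deck transformation of $f$.
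\end{proof}

\section{Proof of the main theorem}

Let $X$ be the surface of Section \ref{Covers}, and let $T=X\times_CX$ be the fiber square of $y$. Choose an Albanese map $a:X\rightarrow A=\Alb(X)$ and define
\[\Phi:T\rightarrow A,\qquad \Phi(s,s')=a(s)-a(s').\]
This map is constant on $\Delta_X$. Our plan is to show that it has three-dimensional image and is constant on no other surface, so that Proposition \ref{Contract} applies. The forms pulled back by $x$ account for two dimensions of the image, and $\alpha$ supplies the third.

To make this precise, let
\[\xi:T\rightarrow C\times C,\qquad\xi(s,s')=(x(s),x(s')).\]
The map $(\xi,y):T\rightarrow C^3$ is finite and surjective. So all fibers of $\xi$ have pure dimension one, and $\xi$ is flat because its source and target are smooth. By the universal property of the Albanese variety, there is a homomorphism $\varphi:A\rightarrow J$ with
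\begin{equation}\label{Compatible}
\varphi\circ\Phi=\delta\circ\xi.
\end{equation}
Moreover, $\alpha$ is the pullback by $a$ of a translation-invariant form on $A$. The pullback of that form by $\Phi$ is
\[\beta=\pr_1^*\alpha-\pr_2^*\alpha.\]
In particular, $\beta$ pulls back to zero on the smooth locus of any subvariety of $T$ on which $\Phi$ is constant.

\begin{lemma}\label{Rank}
The image of $\Phi$ has dimension $3$.
\end{lemma}

\begin{proof}
Suppose that $\dim\Phi(T)\leq2$. By (\ref{Compatible}) and Lemma \ref{Difference}, $\varphi:\Phi(T)\rightarrow J$ is surjective, hence generically finite. It follows that $\Phi$ takes only finitely many values on a general fiber of $\xi$. Let $\mathcal H$ be an ample line bundle on $A$. Then $\Phi^*\mathcal H$ has degree $0$ on a general fiber of $\xi$, and so on every fiber by flatness. Its degree on any curve is non-negative. Therefore $\Phi$ is constant on every component of every fiber of $\xi$.

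However, for $c\in C$ the fiber $\xi^{-1}(c,c)$ contains the curve $\{(s,\zeta s):x(s)=c\}$, which is a copy of $x^{-1}(c)$. The pullback of $\beta$ to this curve is $(1-\lambda)\alpha$, and this is non-zero by Proposition \ref{Surface}(2). We have reached a contradiction.
\end{proof}

\begin{lemma}\label{OnlyDiagonal}
If $\Phi$ is constant on an irreducible surface $W\subset T$, then $W=\Delta_X$.
\end{lemma}

\begin{proof}
The image $\xi(W)$ has positive dimension, and by (\ref{Compatible}) it lies in a fiber of $\delta$. By Lemma \ref{Difference} it equals $\Delta_C$. So for $(s,s')\in W$, the points $f(s)$ and $f(s')$ have the same image in $C\times C$, and they differ by an element of $K$. As $W$ is connected, there is a single $t\in K$ such that $W$ lies in
\[W_t=\{(s,s')\in T: f(s')=\tau_t(f(s))\}.\]
The fibers of both projections $W_t\rightarrow X$ have at most three points. In particular both projections $W\rightarrow X$ are finite and surjective.

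The automorphism $\zeta_2(s,s')=(s,\zeta s')$ of $T$ preserves $W_t$. Suppose it preserves $W$. Then $\beta$ and $\zeta_2^*\beta$ both pull back to zero on $W$, and so does their difference $(\lambda-1)\pr_2^*\alpha$. This is impossible, because $\pr_2:W\rightarrow X$ is surjective and $\alpha\neq0$.

Hence $W$, $\zeta_2W$ and $\zeta_2^2W$ are three distinct components of $W_t$, each mapped onto $X$ by $\pr_1$. It follows that $\pr_1:W\rightarrow X$ is finite and birational, so it is an isomorphism since $X$ is smooth. Thus $W$ is the graph of a morphism $g:X\rightarrow X$ with $f\circ g=\tau_t\circ f$. This morphism is finite of degree one, so it is an automorphism. By Proposition \ref{Surface}(3), $g=\zeta^j$ for some $j$. The pullback of $\beta$ to the graph of $\zeta^j$ is $(1-\lambda^j)\alpha$, so $3$ divides $j$ and $W=\Delta_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
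We first treat $n=74$. Embed $A$ in a projective space. By Lemmas \ref{Rank} and \ref{OnlyDiagonal} and Proposition \ref{Contract}, the preimage $Y$ of a general hyperplane under $\Phi$ is a smooth connected projective surface with $\pi_1(Y)\cong\pi_1(T\setminus\Delta_X)$. Since the fibers of $y$ have genus $37$, the sequence (\ref{Bundle}) becomes
\[1\rightarrow F_{74}\rightarrow\pi_1(Y)\rightarrow\pi_1(X)\rightarrow1.\]

For the other ranks, fix $1\leq k\leq d$. Let $C_d\rightarrow C$ be the cyclic unramified cover given by the homomorphism $\pi_1(C)\rightarrow\Lambda\rightarrow\Z/d$ which sends $a_1$ to $1$ and $a_2,b_1,b_2$ to $0$. Let $X_d\rightarrow X$ be its pullback along $x$. Since $a_1\in\Lambda'$, a loop in $C$ of class $a_1$ lifts to a loop in any fiber of $y:Z\rightarrow C$. If it is based at a point of $D$, it lifts further to a loop in the corresponding fiber of $y:X\rightarrow C$, because $f$ is totally ramified there. Therefore $y:X_d\rightarrow C$ has connected fibers, of genus $36d+1$. It is a Kodaira fibration by the argument of Proposition \ref{Surface}(1).

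Let $T_d$ be the fiber square of $y:X_d\rightarrow C$. It comes with an unramified cover $e:T_d\rightarrow T$ and a map $\xi_d:T_d\rightarrow C_d\times C_d$ lifting $\xi$. The preimage $e^{-1}(\Delta_X)$ is the disjoint union of the graphs $\Delta_1,\ldots,\Delta_d$ of the deck transformations of $X_d\rightarrow X$. They are mapped by $\xi_d$ onto the graphs $\Gamma_1,\ldots,\Gamma_d$ of the deck transformations of $C_d\rightarrow C$.

We claim that there is a morphism $h:C_d\times C_d\rightarrow P_k$ to a projective surface which is constant on $\Gamma_j$ exactly when $j\leq k$. Let $\nu:C_d\times C_d\rightarrow P$ be the first map in the Stein factorization of $C_d\times C_d\rightarrow C\times C\xrightarrow{\delta}J$. The surface $P$ is projective. By Lemma \ref{Difference}, $\nu$ contracts the disjoint curves $\Gamma_j$ to distinct points $o_j$ and is an isomorphism elsewhere. Define $P_k$ by gluing $\nu^{-1}(P\setminus\{o_1,\ldots,o_k\})$ to $P\setminus\{o_{k+1},\ldots,o_d\}$ along $P\setminus\{o_1,\ldots,o_d\}$. Then $\nu$ factors through a morphism $h$ to $P_k$ which contracts just $\Gamma_1,\ldots,\Gamma_k$. The map $P_k\rightarrow P$ is proper, and the Cartier divisor $-\sum_{j>k}\Gamma_j$ is relatively ample for it because $\Gamma_j^2=\chi(C_d)<0$. So $P_k$ is projective, which proves the claim.

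Now consider
\[(\Phi\circ e,\ h\circ\xi_d):T_d\rightarrow A\times P_k.\]
Its image has dimension $3$ by Lemma \ref{Rank}. By Lemma \ref{OnlyDiagonal} and the choice of $h$, the irreducible surfaces on which it is constant are exactly $\Delta_1,\ldots,\Delta_k$. Proposition \ref{Contract} gives a smooth connected projective surface $Y$ with
\[\pi_1(Y)\cong\pi_1\big(T_d\setminus(\Delta_1\cup\cdots\cup\Delta_k)\big).\]
The $\Delta_j$ are disjoint sections of $\pr_2:T_d\rightarrow X_d$. So this complement is a fiber bundle over the aspherical surface $X_d$, and its fiber is a surface of genus $36d+1$ with $k$ punctures. We obtain
\[1\rightarrow F_{72d+k+1}\rightarrow\pi_1(Y)\rightarrow\pi_1(X_d)\rightarrow1.\]

Finally, let $n\geq5186=72^2+2$ and write $n-2=72d+(k-1)$ with $1\leq k\leq72$. Then $d\geq72\geq k$, so the rank $n$ occurs.
\end{proof}

\section{Actions on Trees and Free Products}

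It remains to prove Theorem \ref{Products}. As in \cite{Nic21}, we extend the action of a free product on its Bass--Serre tree to the ambient group and apply the theorem of Gromov--Schoen. The additional steps are to use quotients with only two free factors, and then to examine the area class of the resulting orbifold. We quote the theorem in the form stated in \cite[\S3.1]{Nic21}.

\begin{thm}\label{Trees}$($Gromov--Schoen \cite{GS92}, see also \cite{Sun03}$)$
Let $X$ be a compact K\"ahler manifold. Suppose that $\pi_1(X)$ acts minimally and without fixed ends on a tree which is neither a point nor a line. Then there is a surjective holomorphic map with connected fibers from $X$ to a closed hyperbolic $2$-orbifold $\Sigma$, such that the kernel of the induced surjection $\pi_1(X)\rightarrow\pi_1^{\mathrm{orb}}(\Sigma)$ acts trivially on the tree.
\end{thm}

Two cases will be handled instead by the fact that the first Betti number of a K\"ahler group is even. Recall that finite index subgroups of K\"ahler groups are K\"ahler.

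\begin{lemma}\label{Parity}
Let $N$ be a finitely generated normal subgroup of a group $E$. If $N$ has a subgroup $N_0$ of index $2$ with $b_1(N_0)=b_1(N)+1$, then $E$ is not K\"ahler.
\end{lemma}

\begin{proof}
The normalizer of $N_0$ contains $N$ and has finite index in $E$, so we may assume that $N_0$ is normal in $E$. The $(-1)$-eigenspace of $N/N_0$ on $H^1(N_0;\Q)$ is a line $\ell$. The group $E$ preserves $\ell$ and the lattice $H^1(N_0;\Z)$, so it acts on $\ell$ by a character $\epsilon:E\rightarrow\{\pm1\}$ with $N\cap\ker\epsilon=N_0$. Let $\Q_\epsilon$ be the corresponding one-dimensional module. As $H^0(N;\Q_\epsilon)=0$, the inflation-restriction sequence gives
\[H^1(E;\Q_\epsilon)\cong H^1(N;\Q_\epsilon)^E\cong\big(H^1(N_0;\Q)\otimes\Q_\epsilon\big)^E=\ell\otimes\Q_\epsilon.\]
Hence $b_1(\ker\epsilon)=b_1(E)+1$, and one of these two numbers is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Products}]
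Lemma \ref{Parity} applies to $F_2$, whose subgroups of index $2$ have rank $3$. It also applies when every $A_i$ has order $2$. In that case $b_1(N)=0$, and the kernel of the character $N\rightarrow\{\pm1\}$ which is non-trivial exactly on $A_1$ and $A_2$ is the free product of $\Z$ with $2m-4$ groups of order $2$. So we may assume that $N=A_1*\cdots*A_m$, where $A_1$ has at least three elements.

Suppose that $N$ is normal in $E=\pi_1(X)$, where $X$ is now any compact K\"ahler manifold. By the Kurosh subgroup theorem, $E$ permutes the $N$-conjugacy classes of the subgroups $A_i$. After passing to a finite index subgroup containing $N$, we may assume that it preserves each class. Fix $j\geq2$. The kernel of the retraction $N\rightarrow A_1*A_j$ which kills the other factors is then normal in $E$. So $E$ acts on $A_1*A_j$ by automorphisms preserving the conjugacy classes of $A_1$ and $A_j$.

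This gives an action of $E$ on the vertices of the Bass--Serre tree of $A_1*A_j$, which we identify with their stabilizers. Since edge stabilizers are trivial, the group generated by the stabilizers of two vertices at distance $r$ moves each of these vertices only by multiples of $2r$. Hence two vertices are adjacent exactly when their stabilizers generate $A_1*A_j$, and $E$ acts on the tree. This action extends that of the subgroup $A_1*A_j\leq E$, which is faithful and minimal and fixes no end. The tree is not a line, by our assumption on $A_1$.

Theorem \ref{Trees} now gives a holomorphic map $X\rightarrow\Sigma$ inducing a homomorphism $\phi:E\rightarrow\Pi=\pi_1^{\mathrm{orb}}(\Sigma)$ which is injective on $A_1*A_j$. The subgroups $\phi(A_1)$ and $\phi(A_j)$ have infinite index in $\Pi$. They are thus fundamental groups of non-compact orientable $2$-orbifolds, and so are free products of cyclic groups. By our hypotheses, $A_1$ and $A_j$ must be finite cyclic. As $j$ was arbitrary, all the $A_i$ are finite.

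Take $j=2$, and let $G$ be the normalizer of $A_1$ in $E$. Then $E=NG$ and $G\cap N=A_1$, so $E/N\cong G/A_1$. Both $N$ and $A_1$ have vanishing real cohomology in positive degrees. By the Hochschild--Serre spectral sequence, the restriction $H^2(E;\R)\rightarrow H^2(G;\R)$ is an isomorphism. On the other hand, $\phi(G)$ normalizes the non-trivial finite rotation group $\phi(A_1)$, so it fixes a point of $\Hy^2$ and is finite. It follows that
\[\phi^*:H^2(\Pi;\R)\rightarrow H^2(E;\R)\]
is zero. But $H^2(\Pi;\R)\cong H^2(\Sigma;\R)\cong\R$, and the composition of $\phi^*$ with $H^2(E;\R)\rightarrow H^2(X;\R)$ is the pullback by $X\rightarrow\Sigma$. This pullback is injective, because $X$ is K\"ahler and the map is holomorphic and surjective. This contradiction completes the proof.
\end{proof}

\end{document}
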